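\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\Sp}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\id}{\operatorname{id}}

\title[Natural families with infinitely many singular values]{Wandering domains and invariant line fields in natural families of entire functions with infinitely many singular values}
\author{Claude}
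\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a transcendental entire function with bounded singular set and infinitely many critical values. We show that the quasiconformal equivalence class of $f$ contains (i) a function with infinitely many attracting cycles; (ii) a function with a wandering domain, provided the critical values satisfy a mild summability condition; and (iii) under a further non-degeneracy condition, a function with an invariant line field on its Julia set. This applies to $(\sin z)/z$ and to quasiperiodic trigonometric polynomials. It gives examples of order $1/2$ whose critical points are all simple.

We also find open subsets of parameter space that contain no hyperbolic and no structurally stable map, and in which each of the three phenomena is dense.
\end{abstract}

\maketitle

\section{Introduction}

An entire function $f$ is \emph{hyperbolic} if its set $S(f)$ of singular values is a compact subset of the union of its attracting basins. Density of hyperbolicity on the real line was proved for polynomials by Kozlovski, Shen and van Strien \cite{KSS}, and the first transcendental families were treated by Rempe-Gillen and van Strien \cite{RvS}. Their functions belong to the \emph{Speiser class} $\Sp$, where $S(f)$ is finite. Such functions have no wandering domains and only finitely many attracting cycles \cite{EL,GK}, and a central step in \cite{RvS} is to exclude invariant line fields on the Julia set. The authors of \cite{RvS} point out that attractors, wandering domains and structural stability may all behave badly once $S(f)$ is infinite.

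This leaves open whether bad behaviour is exceptional or is a normal feature of families with infinitely many singular values. The natural place to ask is the \emph{Eremenko--Lyubich class} $\B$ of transcendental entire functions with bounded singular set. For $f\in\B$, the \emph{natural family} $M_f$ consists of all entire functions $\psi\circ f\circ\phi^{-1}$, where $\psi$ and $\phi$ are quasiconformal homeomorphisms of $\C$.

The first wandering domain in class $\B$ is due to Bishop \cite{Bi}. Univalent examples were found by Fagella, Jarque and Lazebnik \cite{FJL}, and examples of finite order by Mart\'i-Pete and Shishikura \cite{MS}. These functions are built for the purpose, with a sequence of discs on which the degree tends to infinity, so the constructions say nothing about a family given in advance. Consider for instance
\[ s(z)=\frac{\sin z}{z}. \]
Its critical points are simple, and its critical values form a sequence tending to $0$. By work of Mihaljevi\'c-Brandt and Rempe-Gillen \cite{MR}, real deformations of $s$ have no wandering domains. We shall see that $M_s$ nevertheless contains functions with wandering domains and functions with invariant line fields, and that this has little to do with the particular function $s$.

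\subsection*{Statement of results for individual families}

\begin{defn}[Tame sequences of critical points]\label{def:tame}
Let $f\in\B$ and $w\in\C$. A sequence $(c_n)$ of critical points of $f$ is \emph{attached to $w$} if the critical values $w_n=f(c_n)$ satisfy
\[ w_n\neq w\quad\text{and}\quad |w_{n+1}-w|/|w_n-w|\to0. \]
Such a sequence is \emph{tame} if there are numbers $H_n\geq2$ with
\begin{equation}\label{eq:sum}
\sum_n 2^{-n}\log H_n<\infty
\end{equation}
such that $|c_n|\leq H_n$, $|w_n-w|\geq1/H_n$, and $|f(z)|\leq H_n$ for $|z-c_n|<1/H_n$. It is \emph{non-degenerate} if the $H_n$ can be chosen so that, in addition, $|f''(c_n)|\geq1/H_n$.
\end{defn}

If $f$ has finite order, tameness just means that
\[ \sum_n2^{-n}\log\frac{|c_n|}{|w_n-w|}<\infty; \]
see Lemma \ref{lem:order}. So almost doubly exponential growth is allowed.

\begin{thm}[Phenomena in a natural family]\label{thm:main}
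Let $f\in\B$ have infinitely many critical values.
\begin{enumerate}
\item[(a)] Some $g\in M_f$ has infinitely many superattracting cycles.
\item[(b)] If $f$ has a tame sequence, then some $g\in M_f$ has a wandering domain.
\item[(c)] If $f$ has a non-degenerate tame sequence, then some $g\in M_f$ has an invariant line field on its Julia set.
\end{enumerate}
\end{thm}

In (c), the Julia set contains a compact set of positive area on which \emph{every} measurable line field extends to an invariant one. Entire functions with invariant line fields were constructed by Eremenko and Lyubich \cite{ELex}. In class $\B$ there are none on the escaping set, by a theorem of Rempe \cite{Re}, and we know of no earlier example on the rest of the Julia set.

The functions $g$ arise as small perturbations.

\begin{thm}[Perturbations]\label{thm:perturb}
Let $f\in\B$, and let $(c_n)$ be attached to $w$. Suppose that $f(w)$ is a repelling fixed point and $f'(w)\neq0$. Then $f$ is a limit in $M_f$ of functions with infinitely many superattracting cycles. If $(c_n)$ is tame, then $f$ is a limit of functions with wandering domains. If $(c_n)$ is also non-degenerate, then $f$ is a limit of functions with invariant line fields on their Julia sets.
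\end{thm}

Following \cite{RvS}, a function has \emph{bounded criticality} if it has no finite asymptotic values and the degrees of its critical points are bounded. For real functions in $\Sp$ with real singular values, this condition is shown there to exclude invariant line fields. In class $\B$ it excludes neither line fields nor wandering domains.

\begin{cor}[Classical functions]\label{cor:examples}
The natural family of each of the functions
\[ \frac{\sin\sqrt z}{\sqrt z},\qquad \frac{\sin z}{z},\qquad \cos z+a\cos\bigl((\sqrt2-1)z\bigr)\quad(a>0\text{ small}) \]
contains a function with a wandering domain and a function with an invariant line field on its Julia set. All these functions have only simple critical points. They can be chosen of order $1/2$ in the first family and of order $1$ in the others. Those in the third family have bounded criticality.
\end{cor}

\subsection*{Open sets without stable maps}
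We call $g$ \emph{structurally stable} if it is topologically conjugate to all nearby maps in its natural family.

\begin{thm}[Robust instability]\label{thm:open}
Let $f\in\B$. Suppose that there is a non-empty open set in $\C$, each point of which has a non-degenerate tame sequence attached to it. Then $M_f$ contains a non-empty open set $\mathcal U$ with the following properties.
\begin{enumerate}
\item[(a)] No map in $\mathcal U$ is hyperbolic or structurally stable.
\item[(b)] Each of the three properties in Theorem \ref{thm:main} holds on a dense subset of $\mathcal U$.
\end{enumerate}
The hypothesis holds for $f(z)=\cos z+a\cos\theta z+ia\cos\theta'z$, where $\theta=2^{1/3}-1$, $\theta'=2^{2/3}-1$ and $a>0$ is small.
\end{thm}

Part (a) is elementary; the content is in (b).

\subsection*{Idea of the proof}
We move the critical value $w_n$ so that its orbit lands on $c_{n+1}$, for all large $n$ at once. Along the way, a small disc is expanded by a factor that is polynomial in $H_n$ and $H_{n+1}$. At the critical point its radius is squared. Condition \eqref{eq:sum} says precisely that these squarings can pay for all the expansion, so high degrees are not needed.

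Sending an orbit from a bounded region to ever more distant critical points is the scheme of \cite{Bi}. Solving infinitely many orbit conditions by a fixed point argument follows Bishop and Lazebnik \cite{BL}; compare also \cite{MS}. Chains of quadratic folds produce wandering domains near homoclinic tangencies in the work of Colli and Vargas \cite{CV} and Kiriki and Soma \cite{KS}. Our line fields come from a version of Comerford's non-autonomous example \cite{Co} that survives perturbation.

\subsection*{Further directions}
Our results concern the limits of the finite-type theory. They do not settle any case of density of hyperbolicity within the Speiser class. They also do not produce a non-hyperbolic map that is structurally stable in its full natural family. Finally, we have not proved that a condition such as \eqref{eq:sum} is necessary. It would be interesting to know whether sufficiently sparse critical values rule out wandering domains throughout $M_f$. Any wandering domain in class $\B$ has to oscillate, as ours do, by \cite{EL} and the recent preprint \cite{DPU}.

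\section{Preparatory definitions and remarks}\label{sec:prep}

\subsection*{Organisation of the paper}
Section \ref{sec:branches} introduces a compact family of perturbations and constructs inverse branches that depend continuously on the perturbation. In Section \ref{sec:connect} we use them to prescribe infinitely many critical orbits, which gives attracting cycles and wandering domains. Section \ref{sec:quadratic} realizes sequences of quadratic polynomials as return maps, and Section \ref{sec:fields} deduces the existence of line fields. The explicit families are treated in Section \ref{sec:examples}.

\subsection*{Definitions}
We write $B(z,r)$ for an open Euclidean disc and $J(f)$ for the Julia set. The letter $C$ denotes large constants, which may change from line to line but never depend on $n$ or on the perturbation.

A function $\psi\circ f\circ\phi^{-1}\in M_f$ is \emph{$\delta$-close} to $f$ if $\psi$ and $\phi$ are $(1+\delta)$-quasiconformal and move each point by less than $\delta$ in the spherical metric. This defines the topology on $M_f$. Convergence in $M_f$ implies locally uniform convergence.

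An \emph{invariant line field on the Julia set} is a measurable choice of tangent lines on a completely invariant subset of $J(f)$ of positive area that is preserved almost everywhere by $f'$.

We use two facts about class $\B$ from \cite{EL}. First, all Fatou components are simply connected. Second, suppose that $S(f)\subset B(0,R)$ and that $T$ is a component of $\{|f|>R\}$. Then there is a conformal map $G\colon\{\re\zeta>\log R\}\to T$ with $f\circ G=\exp$.

\subsection*{Distortion estimates}
The Koebe theorems are used throughout. For quasiconformal maps see \cite{LV}. Let $\mathcal Q$ be a compact family of $K$-quasiconformal homeomorphisms of $\C$. Its elements are uniformly quasisymmetric. They and their inverses are uniformly H\"older continuous in the spherical metric. Hence, for $\phi\in\mathcal Q$ and $H\geq2$,
\begin{equation}\label{eq:holder}
|z|\leq H,\ \ |z-z'|\geq\frac1H\quad\Longrightarrow\quad |\phi(z)|\leq H^C,\ \ |\phi(z)-\phi(z')|\geq H^{-C}.
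\end{equation}

\subsection*{Tame sequences}

\begin{lem}[Quasiconformal invariance]\label{lem:inv}
Let $(c_n)$ be tame for $f$, and let $g=\psi\circ f\circ\phi^{-1}$ be entire with $\psi,\phi\in\mathcal Q$. Put $c_n'=\phi(c_n)$ and $w_n'=\psi(w_n)$. Then $(c_n')$ is a tame sequence for $g$, attached to $\psi(w)$, with $H_n^C$ in place of $H_n$. Moreover,
\begin{equation}\label{eq:upper}
|g(c_n'+z)-w_n'|\leq H_n^C|z|^2\qquad\text{for }|z|\leq H_n^{-C}.
\end{equation}
If $(c_n)$ is non-degenerate, then $H_n^{-C}\leq|g''(c_n')|\leq H_n^C$ and
\begin{equation}\label{eq:local}
g(c_n'+z)-w_n'=\tfrac12g''(c_n')\,z^2\bigl(1+O(H_n^C|z|)\bigr)\qquad\text{for }|z|\leq H_n^{-C}.
\end{equation}
\end{lem}

\begin{proof}
Tameness follows from quasisymmetry and \eqref{eq:holder}. The Cauchy estimates then give \eqref{eq:upper} and the upper bound on $g''$. They also give \eqref{eq:local}, once we have the lower bound on $g''$.

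In the non-degenerate case, the Cauchy estimates for $f$ show that $|f(z)-w_n|\geq|z-c_n|^2/(4H_n)$ on a disc $D$ about $c_n$ of radius $H_n^{-C}$. So $(g(z)-w_n')/(z-c_n')^2$ has no zeros in $\phi(D)$. By \eqref{eq:holder}, its modulus on the boundary is at least $H_n^{-C}$. The minimum principle gives the lower bound.
\end{proof}

\begin{lem}[Finite order]\label{lem:order}
If $f\in\B$ has finite order, then $|f|\leq C$ on $B(c,|c|^{-C})$ for all large critical points $c$.
\end{lem}

\begin{proof}
Let $S(f)\subset B(0,R)$, and let $\rho$ be the distance from $c$ to $\{|f|\geq eR\}$. We may assume that $\rho<1$. A nearest point has the form $G(\zeta)$, where $G$ is as above and $\re\zeta=\log R+1$. As $G$ omits $c$, Koebe's theorems give $|G'(\zeta)|\leq4\rho$ and $|G(\zeta+t)-G(\zeta)|\leq6\rho t^2$ for $t\geq1$. Taking $t=\rho^{-1/2}$, we find a point within distance $7$ of $c$ where $\log|f|\geq\log R+\rho^{-1/2}$. Since $f$ has finite order, $\rho\geq|c|^{-C}$.
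\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:perturb}]
The critical values accumulate at some point $w$, so there is a sequence attached to $w$. In (b) and (c) we use the given sequence instead.

Choose $q\notin S(f)$. It has infinitely many preimages, all simple. Fix one of them, $p_0$, and let $p_1$ be another. Let $A$ be the affine map with $A(q)=p_0$ and $A(w)=p_1$. Then $f\circ A$ fixes $q$ and maps $w$ to $q$ with non-zero derivative. The multiplier at $q$ is $f'(p_0)(p_1-p_0)/(w-q)$, so $q$ is repelling if $p_1$ is large. By Lemma \ref{lem:inv}, Theorem \ref{thm:perturb} applies to $f\circ A\in M_f$.
\end{proof}

\section{Inverse branches}\label{sec:branches}

Until the end of Section \ref{sec:fields} we assume that $f\in\B$ and
\[ f(w)=q=f(q),\qquad f'(w)\neq0,\qquad \lambda:=f'(q),\quad|\lambda|>1. \]
The case $q=w$ is allowed.

\subsection*{A compact family of perturbations}
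Fix $\eps\in(0,1/3]$, and let $s_0$ be a large number. Let $X$ be the set of $\eps$-Lipschitz functions $\chi\colon\R\to\C$ that vanish on $(-\infty,s_0]$. This set is convex, and it is compact in the topology of locally uniform convergence. For $\chi\in X$ define $\psi_\chi(w)=w$ and
\[ \psi_\chi(z)=w+(z-w)\exp\chi\bigl(-\log|z-w|\bigr)\qquad(z\neq w). \]
In the coordinate $\log(z-w)$, this map differs from the identity by an $\eps$-Lipschitz function. So $\psi_\chi$ is quasiconformal, with dilatation at most $(1+\eps)/(1-\eps)\leq2$. It is the identity outside $B(w,e^{-s_0})$.

By the Measurable Riemann Mapping Theorem, there is a quasiconformal map $\phi_\chi$ with the same maximal dilatation such that
\[ f_\chi:=\psi_\chi\circ f\circ\phi_\chi^{-1} \]
is entire. It is unique if we require that it fix $w$ and $q$, or $w$ and $w+1$ when $q=w$. For large $s_0$ we have $f_\chi(w)=q=f_\chi(q)$. Put $\lambda_\chi=f_\chi'(q)$.

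\begin{lem}[Continuity]\label{lem:cont}
The maps $\psi_\chi$, $\phi_\chi$ and $f_\chi$ depend continuously on $\chi$. As $s_0\to\infty$, they converge locally uniformly to $\id$, $\id$ and $f$, uniformly in $\chi$.
\end{lem}

\begin{proof}
This is clear for $\psi_\chi$. The maps $\phi_\chi$ lie in a compact family. If $\psi_\chi\to\psi$ and $\phi_\chi\to\phi$ along a sequence, then $\psi\circ f\circ\phi^{-1}$ is entire. Together with the normalization, this determines $\phi$.
\end{proof}

In particular, all $f_\chi$ are as close to $f$ in $M_f$ as we like, provided that $\eps$ is small and $s_0$ is large.

\subsection*{From infinity to the point $w$}

\begin{prop}[Long inverse branches]\label{prop:branch}
Let $s_0$ be sufficiently large. For every sufficiently large $a\in\C$, every sufficiently large integer $m$ and every integer $j\geq\log|a|$, there are inverse branches
\[ h_\chi\colon B(\phi_\chi(a),1)\to\C \]
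of $f_\chi^{\,m+j+1}$, depending continuously on $\chi\in X$, such that:
\begin{enumerate}
\item[(a)] $h_\chi(z)=w+\lambda_\chi^{-m}\exp E(\chi,z)$, where $E$ is continuous and $|E|\leq C$;
\item[(b)] $e^{-Cj}\leq|\lambda_\chi^m\,h_\chi'(z)|\leq C2^{-j}$;
\item[(c)] $\dist(h_\chi(z),J(f_\chi))\leq Cj2^{-j}$.
\end{enumerate}
The constants do not depend on $a$, $m$ or $j$.
\end{prop}

\begin{proof}
We first pull back towards an auxiliary fixed point $p_\chi$, and then from $p_\chi$ towards $w$.

\smallskip\noindent\emph{Step 1: a contraction in logarithmic coordinates.}
Choose $R$ such that $B(0,R-1)$ contains $S(f)$, $f(0)$ and $B(w,1)$. Let $G$ be as in Section \ref{sec:prep}. Put $r=\log R+8\pi$ and $\Pi=\{\re\zeta\geq r\}$. Note that $G(\zeta)\to\infty$ as $\zeta\to\infty$ in $\Pi$.

Since $\psi_\chi$ is the identity on $\{|z|>R\}$, we have $f_\chi\circ\phi_\chi\circ G=\exp$. So $\phi_\chi\circ G$ is conformal, and it omits $0$ if $s_0$ is large. Let $\Gamma_\chi$ be a branch of $\log(\phi_\chi\circ G)$ that is continuous in $\chi$ and close to $\Gamma_0$ on compact sets. It is univalent, and its image contains no disc of radius greater than $\pi$. Koebe's theorems give
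\begin{equation}\label{eq:gamma}
C^{-1}(1+|\zeta|)^{-C}\leq|\Gamma_\chi'(\zeta)|\leq\tfrac12\qquad(\zeta\in\Pi).
\end{equation}

By compactness of the normalized $2$-quasiconformal maps, there are $\rho_1<\rho_2$, independent of $s_0$ and $\chi$, such that for $\zeta\in\Pi$
\[ |\zeta|\geq\rho_1\ \Longrightarrow\ \re\Gamma_\chi(\zeta)\geq r,\qquad |\zeta|\geq\rho_2\ \Longrightarrow\ \re\Gamma_\chi(\zeta)\geq\rho_1. \]
For $|\zeta|\leq\rho_2$ we have $|\Gamma_\chi-\Gamma_0|\leq1$, once $s_0$ is large. Hence, for every large integer $k$, the maps
\[ \Theta_\chi:=\Gamma_\chi+2\pi ik \]
send the closed set $Q=\{\zeta\in\Pi:|\zeta|\geq\rho_1\}$ into itself. As $\Pi$ is convex, they contract distances by a factor of at least $2$. So $\Theta_\chi$ has a fixed point $\xi_\chi\in Q$. The relation
\[ f_\chi(\exp\Theta_\chi(\zeta))=\exp\zeta \]
shows that $p_\chi=\exp\xi_\chi$ is a repelling fixed point of $f_\chi$.

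\smallskip\noindent\emph{Step 2: linearization.}
Let $L_\chi$ be the entire function with $L_\chi(0)=q$, $L_\chi'(0)=1$ and $L_\chi(\lambda_\chi z)=f_\chi(L_\chi(z))$. It depends continuously on the map $f_\chi$. By Nevanlinna's second main theorem, all but at most two values have a simple preimage under $L_0$. If we let $k\to\infty$, then $\xi_0-\Gamma_0(\xi_0)=2\pi ik$ forces $\xi_0\to\infty$, and so $p_0=G(\xi_0)\to\infty$. We can therefore fix $k$ such that $p_0=L_0(z_*)$ with $z_*\neq0$ and $L_0'(z_*)\neq0$.

As $s_0\to\infty$, we have $\xi_\chi\to\xi_0$ and $L_\chi\to L_0$. So there is $\eta>0$ such that, for large $s_0$, there are branches
\[ \beta_\chi\colon B(\xi_0,\eta)\to B(z_*,|z_*|/2) \]
of $L_\chi^{-1}\circ\exp$, and $|\xi_\chi-\xi_0|<\eta/2$. Also let $u_\chi$ be the branch of $f_\chi^{-1}\circ L_\chi$ with $u_\chi(0)=w$, defined on a fixed small disc about $0$. Both $\beta_\chi$ and $u_\chi$ are continuous in $\chi$, with derivatives bounded above and below.

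\smallskip\noindent\emph{Step 3: composition.}
There is a branch of $\log\phi_\chi(a)$, continuous in $\chi$, of modulus at most $C\log|a|$. Indeed, $\phi_\chi$ is close to the identity on a fixed large circle. By quasisymmetry, $\log\phi_\chi$ changes by a bounded amount along each radial segment $[z,2z]$ outside this circle.

For large $a$, this branch of the logarithm maps $B(\phi_\chi(a),1)$ into $Q$. For $z$ in this disc put $\zeta_i=\Theta_\chi^i(\log z)$. Then
\begin{equation}\label{eq:conv}
|\zeta_i-\xi_\chi|\leq C2^{-i}\log|a|\leq C2^{-i}j.
\end{equation}
In particular $\zeta_j\in B(\xi_0,\eta)$, and we may define
\[ h_\chi(z)=u_\chi\bigl(\lambda_\chi^{-m}\beta_\chi(\zeta_j)\bigr). \]
Then $f_\chi^{m+1}(h_\chi(z))=\exp\zeta_j$, and $f_\chi^{j}$ maps this point to $z$.

Property (a) holds because $\beta_\chi$ takes values in $B(z_*,|z_*|/2)$, while $(u_\chi(v)-w)/v$ is close to $u_0'(0)\neq0$ for small $v$. The upper bound in (b) follows from \eqref{eq:gamma}. For the lower bound we also use $|z|\leq e^{Cj}$ and $\sum_{i<j}\log(1+|\zeta_i|)\leq Cj$, which follows from \eqref{eq:conv}. Finally, $u_\chi(\lambda_\chi^{-m}\beta_\chi(\xi_\chi))$ is an iterated preimage of $p_\chi$, so \eqref{eq:conv} gives (c).
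\end{proof}

\section{Prescribing critical orbits}\label{sec:connect}

Let $(c_n)$ be attached to $w$, and put
\[ s_n=-\log|w_n-w|,\qquad m_n=\bigl\lfloor s_n/\log|\lambda|\bigr\rfloor. \]
Then $s_{n+1}-s_n\to\infty$ and $c_n\to\infty$. Suppose that we are given points $a_n\to\infty$ and integers $j_n\geq\log|a_n|$. For large $n$, let $h_{n,\chi}$ be the branch from Proposition \ref{prop:branch} for $(a_n,m_n,j_n)$.

\begin{prop}[Simultaneous connections]\label{prop:connect}
Let $s_0$ be sufficiently large. Then the following holds for every sufficiently large $N$. Given continuous functions $b_n\colon X\to\C$ with $|b_n|\leq1/2$, there is $\chi\in X$ such that
\begin{equation}\label{eq:connect}
\psi_\chi(w_n)=h_{n,\chi}\bigl(\phi_\chi(a_n)+b_n(\chi)\bigr)\qquad\text{for all }n\geq N.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:cont}, we can choose $s_0$ so large that
\begin{equation}\label{eq:mult}
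|\log(\lambda_\chi/\lambda)|\leq\tfrac\eps4\log|\lambda|\qquad\text{for all }\chi\in X.
\end{equation}
The numbers $\lambda^{-m_n}/(w_n-w)$ are bounded away from $0$ and $\infty$. So, by Proposition \ref{prop:branch}(a), the right-hand side of \eqref{eq:connect} equals $w+(w_n-w)\exp t_n(\chi)$, where $t_n$ is continuous and
\[ |t_n(\chi)+m_n\log(\lambda_\chi/\lambda)|\leq C. \]
The constant does not depend on the $b_n$. By \eqref{eq:mult},
\[ |t_n|\leq\tfrac\eps4s_n+C\quad\text{and}\quad|t_{n+1}-t_n|\leq\tfrac\eps4(s_{n+1}-s_n)+C. \]
If $N$ is large, it follows that
\[ |t_N|\leq\eps(s_N-s_0)\quad\text{and}\quad|t_{n+1}-t_n|\leq\eps(s_{n+1}-s_n)\qquad(n\geq N). \]

Let $T(\chi)$ be the piecewise affine function that vanishes on $(-\infty,s_0]$ and takes the value $t_n(\chi)$ at $s_n$ for $n\geq N$. We have shown that $T(\chi)\in X$, and $T\colon X\to X$ is continuous. By the Schauder--Tychonoff theorem, $T$ has a fixed point $\chi$. Then $\chi(s_n)=t_n(\chi)$ for $n\geq N$, which is \eqref{eq:connect}.
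\end{proof}

From now on we write $c_n'=\phi_\chi(c_n)$, $w_n'=\psi_\chi(w_n)$, $h_n=h_{n,\chi}$ and $\tau_n=m_n+j_n+2$. For $g=f_\chi$, equation \eqref{eq:connect} gives
\[ g^{\tau_n}(c_n')=\phi_\chi(a_n)+b_n(\chi). \]
If $(c_n)$ is tame, then $H_n^{-2}\leq|\lambda_\chi|^{-m_n}\leq1$ by \eqref{eq:mult}. So Proposition \ref{prop:branch}(b) becomes
\begin{equation}\label{eq:der}
H_n^{-2}e^{-Cj_n}\leq|h_n'|\leq C2^{-j_n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:perturb}: attracting cycles]
Take $a_n=c_n$, $j_n=\lceil\log|c_n|\rceil$ and $b_n=0$. Then every $c_n'$ with $n\geq N$ is a periodic critical point of $g$. As $c_n'\to\infty$, these points lie on infinitely many different cycles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perturb}: wandering domains]
Take $a_n=c_{n+1}$, $j_n=\lceil\log H_{n+1}\rceil$ and $b_n=0$, so that $h_n(c_{n+1}')=w_n'$. By \eqref{eq:der} and Koebe's theorem,
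\[ h_n\bigl(B(c_{n+1}',\rho)\bigr)\supset B\bigl(w_n',(H_nH_{n+1})^{-C}\rho\bigr)\qquad(\rho\leq1). \]
Combining this with \eqref{eq:upper}, we find $A_n=(H_nH_{n+1})^C$ such that
\[ g^{\tau_n}\bigl(B(c_n',\rho)\bigr)\subset B(c_{n+1}',A_n\rho^2)\qquad\text{whenever }A_n\rho^2\leq1. \]
By \eqref{eq:sum}, we can define $r_n\in(0,1)$ by
\[ \log\frac1{r_n}=\sum_{i\geq n}2^{n-i-1}\log A_i. \]
Then $A_nr_n^2=r_{n+1}$. So $g^{\tau_n}$ maps $B(c_n',r_n)$ into $B(c_{n+1}',r_{n+1})$ for every $n\geq N$.

All orbits starting in $B(c_N',r_N)$ are therefore unbounded. Since periodic points are dense in the Julia set, this disc lies in the Fatou set. The orbit of $c_N'$ is unbounded and also accumulates at $w$. In a periodic Fatou component of an entire function, every orbit is bounded or tends to infinity \cite{Be}. Hence $c_N'$ lies in a wandering domain.
\end{proof}

\section{Quadratic return maps}\label{sec:quadratic}

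In the non-degenerate case we can prescribe the return maps themselves, up to a small error. Write $Q_\alpha(z)=z^2+\alpha$.

\begin{thm}[Realizing sequences of quadratic polynomials]\label{thm:quadratic}
Suppose that a non-degenerate tame sequence is attached to $w$. Let $\delta>0$, and let $|\alpha_i|\leq2$ for $i\geq0$. Then there are a function $g\in M_f$ arbitrarily close to $f$, affine maps $A_i$ and integers $k_i\geq1$ with the following properties.
\begin{enumerate}
\item[(a)] The maps $P_i=A_{i+1}^{-1}\circ g^{k_i}\circ A_i$ satisfy $|P_i-Q_{\alpha_i}|\leq\delta2^{-i}$ on $B(0,5)$.
\item[(b)] As $i\to\infty$, we have $A_i\to\infty$ and $g\circ A_i\to w$, uniformly on $B(0,5)$.
\item[(c)] The distances $\dist(0,A_i^{-1}(J(g)))$ are bounded.
\end{enumerate}
\end{thm}

\begin{proof}
We apply Proposition \ref{prop:connect} with $a_n=c_{n+1}$ and
\[ j_n=\lceil D\,(n+\log H_n+\log H_{n+1})\rceil. \]
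Here $D$ is large compared with the constants $C$ in \eqref{eq:local} and \eqref{eq:der}, which do not depend on it. For $\chi\in X$ put
\[ \kappa_n(\chi)=\frac{f_\chi''(c_n')}{2h_n'(c_{n+1}')}. \]
By Lemma \ref{lem:inv} and \eqref{eq:der}, we have $2^{j_n/2}\leq|\kappa_n|\leq e^{Cj_n}$.

Let $N$ be large. Define $r_n(\chi)\in\C$ for $n\geq N$ by
\[ \log\frac1{r_N}=\sum_{i\geq N}2^{N-i-1}\log|\kappa_i|,\qquad r_{n+1}=\kappa_nr_n^2. \]
By \eqref{eq:sum} the series converges uniformly in $\chi$, so each $r_n$ is continuous. By induction,
\[ \log\frac1{|r_n|}=\sum_{i\geq n}2^{n-i-1}\log|\kappa_i|. \]
Hence
\begin{equation}\label{eq:r}
|r_n|\leq2^{-j_n/4}\quad\text{and}\quad 2^{-n}\log|r_n|\to0.
\end{equation}
Put $b_n=\alpha_{n-N}\,r_{n+1}$. Let $\chi$ be given by Proposition \ref{prop:connect}, and let $g=f_\chi$. For $n=N+i$, define $A_i(z)=c_n'+r_nz$ and $k_i=\tau_n$. Property (b) follows from \eqref{eq:upper} and \eqref{eq:r}.

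To prove (a), consider the normalized univalent map
\[ \tilde h(u)=\frac{h_n(c_{n+1}'+r_{n+1}u)-h_n(c_{n+1}')}{h_n'(c_{n+1}')\,r_{n+1}}. \]
By Koebe's theorem, $\tilde h(u)=u+O(|r_{n+1}|)$ on bounded sets. We have $w_n'=h_n(c_{n+1}'+r_{n+1}\alpha_i)$ and $\frac12g''(c_n')r_n^2=h_n'(c_{n+1}')r_{n+1}$. So \eqref{eq:local} shows that, for $|z|<5$,
\[ P_i(z)=\tilde h^{-1}\Bigl(\tilde h(\alpha_i)+z^2\bigl(1+O(H_n^C|r_n|)\bigr)\Bigr)=z^2+\alpha_i+O\bigl(H_n^C|r_n|+|r_{n+1}|\bigr). \]
By \eqref{eq:r} and the choice of $D$, the error is $O(4^{-n})$. This is at most $\delta2^{-i}$ if $N$ is large.

To prove (c), put $\varrho_n=\dist(c_n',J(g))$. By \eqref{eq:local} and Rouch\'e's theorem, every point $y$ with $|y-w_n'|\leq H_n^{-C}$ has a preimage $c_n'+z$ with
\begin{equation}\label{eq:pre}
|z|^2\leq4|y-w_n'|/|g''(c_n')|.
\end{equation}
By Proposition \ref{prop:branch}(c), there is $y\in J(g)$ with $|y-w_n'|\leq Cj_n2^{-j_n}$. So \eqref{eq:pre} gives $\varrho_n\leq1/2$ for all large $n$.

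Now take $y=h_n(u)$, where $u\in J(g)$ and $|u-c_{n+1}'|=\varrho_{n+1}$. Then $y\in J(g)$, and
\[ |y-w_n'|\leq C|h_n'(c_{n+1}')|\,(\varrho_{n+1}+2|r_{n+1}|)\leq C2^{-j_n}. \]
Applying \eqref{eq:pre} again, we see that $R_n=\varrho_n/|r_n|$ satisfies
\[ R_n^2\leq C_0\max(R_{n+1},C_0) \]
for some constant $C_0\geq1$ and all large $n$. So $x_n=\log\max(R_n/C_0,1)$ satisfies $x_n\leq x_{n+1}/2$. By \eqref{eq:r},
\[ x_n\leq2^{-l}x_{n+l}\leq2^{-l}\log(1/|r_{n+l}|)\to0\qquad(l\to\infty). \]
Thus $R_n\leq C_0$ for all large $n$.
\end{proof}

\section{Invariant line fields}\label{sec:fields}

\subsection*{Cutting a disc by quadratic polynomials}
A \emph{block} is a finite composition of maps $Q_\alpha$ with $|\alpha|\leq2$. Under such maps, the modulus of any point outside $\overline{B(0,2)}$ increases.

By Siegel's theorem there is $\alpha_*$, with $|\alpha_*|\leq3/4$, such that $Q_{\alpha_*}$ has a Siegel disc. Its centre $\omega$ satisfies $|\omega|=1/2$. For $t\leq2$, let $\Delta_t$ be the image of $B(0,t)$ under a linearizing map, scaled so that $\Delta_2\subset B(\omega,1/100)$.

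\begin{lem}[Cutting]\label{lem:cut}
For every $\eta>0$ there are a block $F$ and a compact set $K\subset\overline{\Delta_1}$ such that:
\begin{enumerate}
\item[(a)] $\area(\Delta_1\setminus K)<\eta$;
\item[(b)] $F$ is injective near $K$, and $F(K)\subset\Delta_{1/2}$;
\item[(c)] the points $x\in\overline{\Delta_1}$ with $|F(x)|>5$ are $\eta$-dense in $\overline{\Delta_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first obtain (a), (b) and $|F(x)|>5$ for a single given point $x\in\overline{\Delta_1}$.

The map $Q_{3/16}$ fixes $1/4$ with multiplier $1/2$, and it maps $B(1/4,1/10)$ univalently into itself. Put $\eps_m=2^{-2m/3}$. Apply the map $Q_\alpha$ that sends $x$ to $1/4$, then $Q_{3/16}^m$, and then the map $Q_\alpha$ that sends $1/4$ to $1/2+\eps_m$. The resulting block $F_m$ is univalent on $B(\omega,1/50)$. By Koenigs' theorem,
\[ F_m=\tfrac12+\eps_m+2^{-m}\bigl(\Phi+o(1)\bigr)\qquad(m\to\infty) \]
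uniformly on $\overline{\Delta_1}$, with $\Phi$ univalent. In the coordinate $u=-1/(z-1/2)$, this reads
\[ u\circ F_m=-1/\eps_m+2^{m/3}\bigl(\Phi+o(1)\bigr). \]
The set $\{\im\Phi=0\}$ has zero area. So, for large $m$, the compact set
\[ K=\{z\in\overline{\Delta_1}:|\im u(F_m(z))|\geq20\} \]
satisfies (a).

In the same coordinate, $Q_{1/4}$ is the map
\[ u\mapsto u+1+\frac1{u-1}, \]
which is injective on $\{|u-1|>1\}$. It multiplies $\im u$ by $1-|u-1|^{-2}$. As long as $|\im u|\geq5$, it increases $\re u$ by at least $4/5$. Along such a piece of orbit we therefore have $\sum|u-1|^{-2}<1$, and $|\im u|$ decreases in total by a factor of less than $3$. So an orbit starting with $|\im u|>19$ stays in $\{|\im u|>6\}$ and tends to infinity.

It follows that all iterates of $Q_{1/4}$ are injective near $F_m(K)$ and converge uniformly to $1/2$ there. On the other hand, $F_m(x)=1/2+\eps_m$ escapes to infinity. Apply $Q_{1/4}$ sufficiently often, and finish with the map $Q_\alpha$ that sends $1/2$ to $\omega$. This gives the required block.

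For the general statement, cover $\overline{\Delta_1}$ by finitely many discs of radius $\eta/2$ that meet $\Delta_1$. We perform one cut for each disc in turn. After each cut, the remaining compact set has been mapped into $\Delta_{1/2}$, injectively and with non-zero derivative. So the next cut can be made to remove as little area from it as we like. In particular, we can ensure that the total loss is less than $\eta$, and that the remaining set always meets every one of the discs. We make the next cut at the image of a remaining point of the next disc.
\end{proof}

\begin{lem}[A robust sequence]\label{lem:robust}
There are $\delta>0$ and parameters $|\alpha_i|\leq2$, $i\geq0$, with the following property. Suppose that the maps $P_i$ are holomorphic on $B(0,5)$ and satisfy $|P_i-Q_{\alpha_i}|\leq\delta2^{-i}$ there. Then there is a compact set $E$ of positive area such that:
\begin{enumerate}
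\item[(a)] every composition $P_i\circ\dots\circ P_0$ is injective on $E$ and maps $E$ into $B(0,3)$;
\item[(b)] every point of $E$ is a limit of points whose orbits leave $\overline{B(0,4)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The sequence consists of blocks $F_1,F_2,\dots$ from Lemma \ref{lem:cut}. Each block is preceded by a \emph{waiting period}, during which $\alpha_i=\alpha_*$.

During a waiting period, $P_i$ differs from a rotation by $O(\delta2^{-i})$ in the linearizing coordinate, in the $C^1$ norm on $\overline{\Delta_1}$. So we can fix $\delta$ and $\gamma\in(0,1)$ such that the composition over any waiting period, however long, maps $\Delta_{3/4}$ injectively into $\Delta_1$ with derivative of modulus at least $\gamma$.

Put $\gamma_1=\gamma$. Given $\gamma_k\in(0,1)$, let $F_k$ and $K_k$ be provided by Lemma \ref{lem:cut} for
\[ \eta_k=4^{-k}\gamma_k^2\area(\Delta_{1/2}). \]
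Put $d_k=\frac12\min(1,\min_{K_k}|F_k'|)$ and $\gamma_{k+1}=\gamma\,d_k\gamma_k$. Every sufficiently small perturbation of the factors of $F_k$ has the following properties.
\begin{itemize}
\item The composition maps $K_k$ injectively into $\Delta_{3/4}$, with derivative of modulus at least $d_k$.
\item The intermediate images of $K_k$ lie in $B(0,3)$.
\item A fixed finite $2\eta_k$-dense subset of $\overline{\Delta_1}$ leaves $\overline{B(0,4)}$.
\end{itemize}
We make the $k$-th waiting period so long that perturbations of size $\delta2^{-i}$ are sufficiently small throughout the $k$-th block. This defines the sequence $(\alpha_i)$.

Now let $(P_i)$ be as in the statement, and let $\Phi_k$ be the composition up to the start of the $k$-th block. Define
\[ E_0=\overline{\Delta_{1/2}},\qquad E_k=\{z\in E_{k-1}:\Phi_k(z)\in K_k\},\qquad E=\bigcap_kE_k. \]
By induction, $\Phi_k$ maps $E_{k-1}$ injectively into $\Delta_1$, with $|\Phi_k'|\geq\gamma_k$. So $\area(E_{k-1}\setminus E_k)\leq\eta_k/\gamma_k^2$. Hence $E$ has positive area, and it satisfies (a).

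Suppose that (b) fails at $x\in E$. Then all $\Phi_k$ are bounded by $4$ on some disc about $x$, and $|\Phi_k'(x)|\geq\gamma_k$. By Landau's theorem, the image of this disc contains $B(\Phi_k(x),c\gamma_k^2)$, where $c>0$ does not depend on $k$. For large $k$ we have $2\eta_k<c\gamma_k^2$. So the image contains a point that leaves $\overline{B(0,4)}$ during the $k$-th block, which is a contradiction.
\end{proof}

\subsection*{Line fields for the entire function}

\begin{proof}[Proof of Theorem \ref{thm:perturb}: line fields]
Apply Theorem \ref{thm:quadratic} with $\delta$ and $(\alpha_i)$ from Lemma \ref{lem:robust}. Let $E$ be the resulting compact set, and put $Y=A_0(E)$ and $T_i=k_0+\dots+k_{i-1}$. Then
\[ P_{i-1}\circ\dots\circ P_0=A_i^{-1}\circ g^{T_i}\circ A_0. \]

We claim that $Y\subset J(g)$. Otherwise there is a disc about some $x\in E$ that $A_0$ maps into the Fatou set. On this disc, $P_{i-1}\circ\dots\circ P_0$ takes values in a simply connected domain, namely the image of a Fatou component under $A_i^{-1}$. By Theorem \ref{thm:quadratic}(c) and Lemma \ref{lem:robust}(a), the boundary of this domain is within bounded distance of the image of $x$. By the Schwarz lemma and Koebe's theorems, the compositions are equicontinuous at $x$. So no point near $x$ leaves $\overline{B(0,4)}$, contrary to Lemma \ref{lem:robust}(b).

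By Lemma \ref{lem:robust}(a), every iterate of $g$ is injective on $Y$. The forward images of $Y$ are also pairwise disjoint. Indeed, suppose that $g^t(y)=g^{t+s}(y')$ with $y,y'\in Y$ and $s\geq1$. Then $g^{T_i}(y)=g^{T_i+s}(y')$ for all large $i$. By Theorem \ref{thm:quadratic}(b), the left-hand side tends to infinity and the right-hand side tends to $g^{s-1}(w)$. This is impossible.

So every point $z$ in the grand orbit of $Y$ satisfies $g^a(z)=g^b(y)$ for a unique $y\in Y$ and a unique value of $a-b$. Discard the countably many grand orbits of critical points. Any measurable line field on $Y$ can then be transported to the rest of the grand orbit of $Y$ by the derivatives of the iterates. The result is an invariant line field on a subset of $J(g)$ of positive area.
\end{proof}

This completes the proofs of Theorems \ref{thm:perturb} and \ref{thm:main}.

\section{Explicit families}\label{sec:examples}

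\subsection*{Quasiperiodic trigonometric polynomials}

\begin{lem}[Critical values of trigonometric sums]\label{lem:trig}
Let $a>0$ be small. Consider
\[ f_1(z)=\cos z+a\cos\bigl((\sqrt2-1)z\bigr)\quad\text{and}\quad f_2(z)=\cos z+a\cos\theta z+ia\cos\theta'z, \]
with $\theta$ and $\theta'$ as in Theorem \ref{thm:open}. Both functions belong to $\B$, have only simple critical points, and have no finite asymptotic values. The critical points of $f_1$ are real.

The set of points to which a non-degenerate tame sequence is attached contains a real interval in the case of $f_1$, and a disc in the case of $f_2$.
\end{lem}

\begin{proof}
Let $f$ be either function. As the additional frequencies lie in $(0,1)$, both $f(z)-\cos z$ and $f'(z)+\sin z$ have modulus at most $2a\cosh(\im z)$. By Rouch\'e's theorem, each strip $|\re z-\pi l|\leq\pi/2$, $l\in\mathbb Z$, contains exactly one critical point, counted with multiplicity, and this point is close to $\pi l$. For $f_1$ it is real by symmetry. In particular, the critical values are bounded.

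Moreover, $|f(z)|\to\infty$ as $|\im z|\to\infty$, and $(-1)^l\re f\geq1-2a$ on the line $\re z=\pi l$. So there are no finite asymptotic values.

We now consider $f_2$. The function
\[ z\mapsto\cos z+a\cos(\theta z+2\pi x)+ia\cos(\theta'z+2\pi x') \]
has a unique critical point near $0$, at which the second derivative is close to $-1$. Its critical value is
\[ \Psi(x,x')=1+a(\cos2\pi x+i\cos2\pi x')+O(a^2), \]
where the estimate holds in the $C^1$ norm. So $\Psi$ maps a neighbourhood of $(1/4,1/4)$ diffeomorphically onto an open set $O\subset\C$. The critical value of $f_2$ at the critical point near $2\pi l$ is $\Psi(l\theta,l\theta')$.

The numbers $1,\theta,\theta'$ are algebraic and linearly independent over $\mathbb Q$. By Liouville's inequality and the Erd\H os--Tur\'an--Koksma inequality \cite[Chapter 2]{KN}, the points $(l\theta,l\theta')$ with $1\leq l\leq\eta^{-C}$ are $\eta$-dense modulo $1$ for all small $\eta$. Let $w\in O$. For every large $n$ there is thus a critical point $c_n$ with
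\[ |c_n|\leq(n!)^C\quad\text{and}\quad 1/n!\leq|f_2(c_n)-w|\leq2/n!. \]
This sequence is tame and non-degenerate, with $H_n=(n!)^C$. The argument for $f_1$ is the same, with one angle instead of two.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The third function is $f_1$. For $s(z)=(\sin z)/z$, the non-zero critical points $c$ are the real solutions of $\tan c=c$, and
\[ |s''(c)|=|s(c)|=(1+c^2)^{-1/2}. \]
The function $s(\sqrt z)$ has critical points $c^2$, with second derivative $s''(c)/(4c^2)$. It has order $1/2$, so by the Denjoy--Carleman--Ahlfors theorem its only finite asymptotic value is $0$. The same then holds for $s$. So both functions belong to $\B$ and have only simple critical points. Choose $c$ comparable to $n!$. By Lemma \ref{lem:order}, this gives non-degenerate tame sequences attached to $0$.

Hence Theorem \ref{thm:main} applies to all three functions. Local degrees and the absence of asymptotic values are preserved in a natural family.

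It remains to check the order. In our construction, $\psi_\chi$ is the identity near infinity, and $\phi_\chi$ is conformal outside the preimage of a bounded set. For the three functions, this preimage has finite area near infinity in the metric $|dz|/|z|$. By the Teichm\"uller--Wittich--Belinskii theorem \cite{LV}, $\phi_\chi(z)/z$ has a finite non-zero limit at infinity. So the order does not change.
\end{proof}

\subsection*{Open sets without stable maps}

\begin{proof}[Proof of Theorem \ref{thm:open}]
For $g\in M_f$, let $O(g)$ be the interior of the set of points to which a non-degenerate tame sequence for $g$ is attached. By Lemma \ref{lem:inv}, we have $O(\psi\circ g\circ\phi^{-1})=\psi(O(g))$. Let $\mathcal U$ be the set of $g\in M_f$ that have a repelling fixed point in $O(g)$. This set is open, since repelling fixed points persist.

To see that $\mathcal U$ is non-empty, take $w\in O(f)$ with a simple preimage $p$. Then $z\mapsto f(p+\mu(z-w))$ belongs to $\mathcal U$ for large $\mu$. Theorem \ref{thm:perturb} applies at every point of $\mathcal U$, which proves (b).

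Let $g\in\mathcal U$, with repelling fixed point $w\in O(g)$. Then $w\in S(g)\cap J(g)$, so $g$ is not hyperbolic. The maps $g_b(z)=g(z+b)$ all have the same critical values. If $v$ is a critical value close to $w$, then $g_b(v)=v$ for some small $b$. On the other hand, for all but countably many $b$, no critical value is fixed by $g_b$. So every neighbourhood of $g$ contains two maps that are not topologically conjugate. This proves (a).

The final claim of the theorem is Lemma \ref{lem:trig}.
\end{proof}

\begin{remark}
The function $f_1$ is real, is bounded on the real axis, and has only real singular values. After precomposition with a suitable real affine map, it has a repelling fixed point in the interior of an interval of singular values. This persists under all small real perturbations, so none of them is hyperbolic. Thus finiteness of the singular set cannot be omitted from \cite[Theorem 1.1]{RvS}. By \cite{MR}, these real perturbations have no wandering domains. By Theorem \ref{thm:perturb}, each of them is a limit of non-real maps that do have wandering domains.
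\end{remark}

\end{document}
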